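# Weights with jump discontinuities and the sharp exponent in Steklov's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the polynomials orthonormal on the unit circle with respect to a weight satisfying $1\le w\le T$. For fixed degree $n$, we show that the $n$-th recurrence coefficient has the largest modulus for a two-valued weight with $2n+2$ jump discontinuities. As $n\to\infty$, we prove that the largest possible uniform norm of the $n$-th polynomial has exact order $n^{\gamma}$, where $\gamma=\frac12-\frac u\pi$ and $\tan u-u=\frac{\pi}{T-1}$. This solves Steklov's growth problem for weights bounded above and below. We also show that the partial sums of the orthogonal expansion are uniformly bounded in $L^p$ for all such weights exactly when $\gamma<1/p<1-\gamma$.

## 1 Introduction and statement of results

Consider the unit circle $\mathbb T=\{z=e^{it}:-\pi<t\le\pi\}$ with the measure $dm=dt/2\pi$ and the norms $\|\cdot\|_p$ of $L^p(m)$. For $T>1$, introduce the class of measurable weights
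$$\mathcal W_T=\{w:\ 1\le w\le T\ \text{ a.e. on }\mathbb T\}.$$
Let $\Phi_n$ be the monic orthogonal polynomials of a measure $\mu$, let $h_n=\int|\Phi_n|^2d\mu$, and let $\varphi_n=\Phi_n/\sqrt{h_n}$. They satisfy the recurrence
$$\Phi_{n+1}=z\Phi_n-\bar\alpha_n\Phi_n^*,\qquad \Phi_n^*(z)=z^n\overline{\Phi_n(1/\bar z)}.$$
Unless another measure is specified, $d\mu=w\,dm$ with $w\in\mathcal W_T$. In that case $1\le h_n\le T$.

Steklov [12] conjectured in 1921 that orthonormal polynomials stay bounded when the weight is bounded away from zero. Rakhmanov [10] disproved this, and Ambroladze [2] gave counterexamples with continuous positive weights. If only a lower bound is imposed on the measure, the largest possible value of $\|\varphi_n\|_\infty$ has order $\sqrt n$, by the theorem of Aptekarev, Denisov and Tulyakov [3].

An upper bound on the weight changes the answer. An argument of Nazarov, recorded in [6, 7], bounds $\varphi_n$ in $L^p$ for some $p=p(T)>2$, and hence gives $\|\varphi_n\|_\infty=O(n^{1/p})$. Denisov [6] constructed weights in $\mathcal W_T$ with power growth. These results place the growth exponent between constant multiples of $T-1$ as $T\to1$, and between
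$$\tfrac12-CT^{-1/4}\qquad\text{and}\qquad \tfrac12-cT^{-1}\tag{1.1}$$
as $T\to\infty$. The $L^p$ estimate was extended to BMO weights in [7] and to Muckenhoupt weights in [1]. To our knowledge, the exponent has not been determined for any $T>1$.

The present work determines it for every $T>1$. Our argument has two points of resemblance with the work of Wu and Xu [13], who study the Gaussian weight with two jumps. They treat the positions of the jumps as variables, and express the derivatives in these variables through the values of the orthogonal polynomials at the jumps. They also transform their Riemann–Hilbert (RH) problem into one with constant jumps.

Here a variation of the weight locates the jumps of an extremal weight, whose number grows with $n$. A scalar model problem with constant jumps gives the asymptotics of the polynomials for a weight assembled from two extremal pieces. In [13] the analysis leads to coupled Painlevé systems. In our problem the stationarity conditions and the model problem can both be solved in elementary terms.

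### 1.1 Statement of results

**The exponent.** Define $u\in(0,\pi/2)$ and $\gamma=\gamma(T)\in(0,1/2)$ by
$$\tan u-u=\frac{\pi}{T-1},\qquad \gamma=\frac12-\frac u\pi .\tag{1.2}$$
The function $\gamma(T)$ is smooth and increasing. Let $W(e^{it})$ equal $T$ for $|t|<u$ and $1$ otherwise. Its Fourier coefficients are
$$W_0=1+\frac{(T-1)u}{\pi},\qquad W_k=\frac{(T-1)\sin ku}{\pi k}\quad(k\ne0),$$
and (1.2) says that
$$W_1/W_0=\cos u=\sin\pi\gamma.\tag{1.3}$$
Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $T$.

**Orthogonal polynomials of finite degree.** Our first result is a sharp bound for the recurrence coefficients.

**Theorem 1.** *Let $n\ge0$, and let $Q$ be a polynomial of degree at most $n$ with no zeros on $\mathbb T$. For every $w\in\mathcal W_T$, the measure $d\mu=w|Q|^{-2}dm$ satisfies*
$$|\alpha_n|\le\cos u .$$
*For $Q=1$, equality holds if and only if $w(z)=W(\eta z^{n+1})$ a.e. for some $\eta\in\mathbb T$.*

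**Growth of the orthogonal polynomials.** The main result is the following.

**Theorem 2.** *For every $T>1$ and all $n\ge1$,*
$$c\,n^{\gamma}\le\sup_{w\in\mathcal W_T}\|\varphi_n\|_\infty\le C\,n^{\gamma}.$$
*For large $n$, the lower bound holds for the weight that equals $T$ where $\sin((n+1)|t|)>\cos u$ and equals $1$ elsewhere.*

**Remark 1.** From (1.2),
$$\gamma=\frac{T-1}{\pi^2}+O\big((T-1)^2\big)\quad(T\to1),\qquad \gamma=\frac12-\Big(\frac{3}{\pi^2T}\Big)^{1/3}+O(T^{-1})\quad(T\to\infty).$$
Thus neither bound in (1.1) has the correct power of $T$.

Steklov posed his question at interior points of an interval. The same exponent appears there.

**Corollary 1.** *Let $p_n$ be orthonormal on $[-1,1]$ with respect to $V(x)\,dx/(\pi\sqrt{1-x^2})$. With suprema taken over $1\le V\le T$, we have for $n\ge1$*
$$c\,n^\gamma\le\sup_V\max_{|x|\le1/2}|p_n(x)|\le\sup_V\max_{|x|\le1}|p_n(x)|\le C\,n^\gamma .$$

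**Mean convergence of the orthogonal expansion.** Let $S_ng=\sum_{k=0}^n\varphi_k\int g\,\overline{\varphi_k}\,w\,dm$.

**Theorem 3.** *(a) If $\gamma<1/p<1-\gamma$, then*
$$\|S_n\|_{L^p\to L^p}+\|\varphi_n\|_p\le C(T,p)$$
*for all $n$ and all $w\in\mathcal W_T$. In particular, $S_ng\to g$ in $L^p$ for every $g$ in the Hardy space $H^p$.*

*(b) For large $n$, $\sup_{w}\|\varphi_n\|_{1/\gamma}\ge c(\log n)^\gamma$. For $p>1/\gamma$, $\sup_w\|\varphi_n\|_p=n^{\gamma-1/p+o(1)}$.*

For example, $\sup_n\|\varphi_n\|_4$ is bounded over $\mathcal W_T$ if and only if $T<(4+3\pi)/(4-\pi)\approx15.64$.

**Asymptotics for a fixed weight.** The extremal weight in Theorem 2 depends on $n$. A single weight can come arbitrarily close to the same rate, but cannot reach it.

**Theorem 4.** *(a) For each fixed $w\in\mathcal W_T$, we have $\|\varphi_n\|_\infty=o(n^\gamma)$.*

*(b) For any positive sequence $\varepsilon_n\to0$, there is a weight taking only the values $1$ and $T$ such that*
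$$\limsup_{n\to\infty}\frac{\|\varphi_n\|_\infty}{\varepsilon_nn^\gamma}=\infty,\qquad \sup_n\|\varphi_n\|_{1/\gamma}=\infty .$$
*For this weight, $\sup_n\|S_n\|_{L^p\to L^p}=\infty$ for every $p\in[1,\infty]$ with $1/p\notin(\gamma,1-\gamma)$.*

### 1.2 Organization of the rest of this paper

Section 2 derives the differential identities and proves Theorem 1. In Section 3 we transfer Theorem 1 from the origin to other points of the disc, and analyze the weights that produce the fastest growth. Theorems 2–4 and Corollary 1 are proved in Section 4.

## 2 Orthogonal polynomials and the extremal jump discontinuities

Throughout,
$$N=n+1,\qquad \mathcal V_n=\operatorname{span}\{z,\dots,z^n\},\qquad \langle f,g\rangle_\mu=\int f\bar g\,d\mu .$$
We use the following standard facts [11, Chapters 1 and 2]. The first two hold for every finite positive measure of infinite support.

**(F1)** The polynomials $z\Phi_n$ and $\Phi_n^*$ are orthogonal to $\mathcal V_n$ and have squared norm $h_n$. The polynomial $\Phi_n^*$ has no zeros in the closed disc, and has the least norm among polynomials of degree at most $n$ with value $1$ at the origin. Moreover,
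$$\langle\Phi_n^*,1\rangle_\mu=h_n,\qquad\langle z\Phi_n,\Phi_n^*\rangle_\mu=\bar\alpha_nh_n,\qquad h_{n+1}=(1-|\alpha_n|^2)h_n .$$

**(F2)** (Bernstein–Szegő) For every trigonometric polynomial $R$ of degree at most $n$,
$$\int R\,d\mu=h_n\int R\,|\Phi_n|^{-2}dm .$$

**(F3)** (Szegő) For $w\in\mathcal W_T$, let $D_w$ be the outer function with $|D_w|^2=w$ on $\mathbb T$ and $D_w(0)>0$. Then $\Phi_n^*\to D_w(0)/D_w$ locally uniformly in the disc.

By (F1), $b=z\Phi_n/\Phi_n^*$ is a Blaschke product of degree $N$ with $b(0)=0$. In particular, $b$ preserves the measure $m$.

### 2.1 Differential identities

**Proposition 1.** *Let $\mu_s=\mu+s\nu$ be positive for small $s\ge0$, where $\nu$ is a finite real measure. Then the derivatives at $s=0$ satisfy*
$$\dot h_n=\int|\Phi_n|^2d\nu,\qquad h_n\dot{\bar\alpha}_n=\int(b-\bar\alpha_n)|\Phi_n|^2d\nu.\tag{2.1}$$

*Proof.* The coefficients of $\Phi_n$ are rational in $s$. Since $\Phi_n$ is monic, both $z\dot\Phi_n$ and $\dot\Phi_n^*$ belong to $\mathcal V_n$. By (F1), they contribute nothing when we differentiate
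$$h_n=\int|\Phi_n^*|^2d\mu_s,\qquad\bar\alpha_nh_n=\int z\Phi_n\overline{\Phi_n^*}\,d\mu_s .$$
On $\mathbb T$ we have $|\Phi_n^*|=|\Phi_n|$ and $z\Phi_n\overline{\Phi_n^*}=b|\Phi_n|^2$. This gives (2.1). ∎

Moving one jump of a step weight corresponds, to first order, to a point mass $\nu$ at that jump. The first formula in (2.1) then becomes the circle version of the identity used in [13, Section 2.1]. The second shows that $|\alpha_n|$ is stationary under all such motions only if the jumps lie on a single level set of the real part of a rotation of $b$.

### 2.2 Proof of Theorem 1

The class $\mathcal W_T$ is weak-\* compact in $L^\infty$, and $\alpha_n$ is a continuous function of finitely many moments. Hence $|\alpha_n|$ attains its maximum $A<1$ at some $w\in\mathcal W_T$. If $A=0$, the inequality is trivial. Otherwise, write $\bar\alpha_n=A\bar\eta$ with $|\eta|=1$, and $A=\cos\vartheta$ with $0<\vartheta<\pi/2$.

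*Location of the jumps.* Let $W^\vartheta(e^{it})$ equal $T$ for $|t|<\vartheta$ and $1$ otherwise, and set $w'=W^\vartheta(\eta b)$. The segment from $w$ to $w'$ lies in $\mathcal W_T$. By maximality and (2.1),
$$\int\big(\operatorname{Re}(\eta b)-A\big)(w'-w)\,\frac{|\Phi_n|^2}{|Q|^2}\,dm\le0 .$$
The integrand is nonnegative, and $\operatorname{Re}(\eta b)=A$ at only finitely many points. Therefore
$$w=W^\vartheta(\eta b)\quad\text{a.e.}\tag{2.2}$$

*Solution of the stationarity condition.* Let $R$ be a trigonometric polynomial of degree at most $n$. For $k\ge1$, we have on $\mathbb T$
$$\frac{R\,b^k}{|\Phi_n|^2}=\frac{z\,(z^nR)\,b^{k-1}}{(\Phi_n^*)^2}.$$
The right side is analytic in the closed disc and vanishes at the origin, so its mean is zero. By conjugation, the left side also has mean zero for $k\le-1$.

Expand (2.2) in powers of $b$. The series converges in $L^2(m)$, because $b$ preserves $m$. We obtain
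$$\int\frac{R\,w}{|\Phi_n|^2}\,dm=W_0^\vartheta\int\frac{R}{|\Phi_n|^2}\,dm ,$$
where $W_k^\vartheta$ are the Fourier coefficients of $W^\vartheta$. Put $\lambda=h_n/W_0^\vartheta$. Comparison with (F2) gives
$$\int R\,w\,\frac{|\Phi_n|^2-\lambda|Q|^2}{|Q|^2|\Phi_n|^2}\,dm=0 .$$
The choice $R=|\Phi_n|^2-\lambda|Q|^2$ is admissible, and it forces
$$|\Phi_n|^2=\lambda|Q|^2\quad\text{on }\mathbb T.\tag{2.3}$$
This last step is the uniqueness argument for rational moment problems; see [4, 8].

By (F1), (2.2) and (2.3),
$$Ah_n=\int\eta b\,|\Phi_n|^2d\mu=\lambda\int\eta b\,W^\vartheta(\eta b)\,dm=\lambda W_1^\vartheta .$$
Hence $\cos\vartheta=W_1^\vartheta/W_0^\vartheta$, which is the equation $\tan\vartheta-\vartheta=\pi/(T-1)$. Thus $\vartheta=u$ and $A=\cos u$.

Finally, let $Q=1$. The weight $W(\eta z^N)$ has $\Phi_n=z^n$ and $|\alpha_n|=W_1/W_0=\cos u$. Conversely, at a maximizer $|\Phi_n|$ is constant on $\mathbb T$ by (2.3). So $\Phi_n=z^n$ and $b=z^N$, and (2.2) gives $w=W(\eta z^N)$. ∎

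## 3 Analysis of the orthogonal polynomials for large degree

### 3.1 A Möbius transformation

We consider the product of a polynomial and its weighted Cauchy transform, the two objects that form a row of the RH solution for orthogonal polynomials. Theorem 1 confines this product to a sector.

**Proposition 2.** *Let $w\in\mathcal W_T$ and $g\in L^2$. Let $q$ be a polynomial of degree at most $N$ such that $z^N\bar q=q$ on $\mathbb T$ and $q-g$ is orthogonal to $\mathcal V_n$ in $L^2(w\,dm)$. For $|a|<1$, define*
$$F(a)=q(a)\int\frac{\zeta}{\zeta-a}\,\overline{(q-g)(\zeta)}\,w(\zeta)\,dm(\zeta),\qquad B(a)^2=\int|g(\zeta)|^2\frac{1-|a|^2}{|\zeta-a|^2}\,dm(\zeta).$$
*If $|a|^N\le1/2$, then there are $\kappa\in[1/4,4T]$ and $\beta\in\mathbb C$ such that*
$$\big|F(a)-\kappa|q(a)|^2(1+\beta)\big|\le2T|q(a)|B(a),\tag{3.1}$$
$$|\beta|\le1-c,\qquad\arcsin|\beta|\le\pi\gamma+C|a|^N.\tag{3.2}$$

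*Proof.* Let $\zeta=M(\xi)=(\xi+a)/(1+\bar a\xi)$. For a function $e$ on $\mathbb T$, set
$$\tilde e(\xi)=(1+\bar a\xi)^Ne(M(\xi)),\qquad d\tilde\mu=\frac{w(M(\xi))}{|1+\bar a\xi|^{2N}}\,dm(\xi).$$
Let $\tilde\Phi_n,\tilde h_n,\tilde\alpha_n$ be the quantities attached to $\tilde\mu$. The change of variables satisfies
$$1+\bar a\xi=\frac{1-|a|^2}{1-\bar a\zeta},\qquad dm(\xi)=\frac{(1-|a|^2)\,\zeta}{(\zeta-a)(1-\bar a\zeta)}\,dm(\zeta).$$
Hence $\|\tilde g\|_{\tilde\mu}^2\le TB(a)^2$, and
$$\langle\xi^j,\tilde e\rangle_{\tilde\mu}=\int k_j\,\bar e\,w\,dm,\qquad k_j(\zeta)=\frac{\zeta(\zeta-a)^{j-1}(1-\bar a\zeta)^{n-j}}{(1-|a|^2)^n}.$$

For $1\le j\le n$, we have $k_j\in\mathcal V_n$. Also $k_0-\zeta/(\zeta-a)\in\mathcal V_n$. Taking $e=q-g$, we see that $\tilde q-\tilde g$ is orthogonal to $\mathcal V_n$ in $L^2(\tilde\mu)$, and that
$$F(a)=q(a)\,\langle1,\tilde q-\tilde g\rangle_{\tilde\mu}=q(a)\,\langle\tilde\Phi_n^*,\tilde q-\tilde g\rangle_{\tilde\mu}.$$

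The function $\tilde q$ is a polynomial of degree at most $N$ with constant term $q(a)$. By the symmetry of $q$, its coefficient of $\xi^N$ is $\overline{q(a)}$. It follows from (F1) that
$$F(a)=\tilde h_n\big(|q(a)|^2+\tilde\alpha_nq(a)^2\big)-q(a)\langle\tilde\Phi_n^*,\tilde g\rangle_{\tilde\mu}.\tag{3.3}$$

To apply Theorem 1, we lower the degree of the denominator of $\tilde\mu$ by one, using the multiplier of Crofoot [5]. Let $\epsilon=|a|^N$ and
$$Q(\xi)=(1+\bar a\xi)^N-\bar a^N(\xi+a)^N=(1+\bar a\xi)^N\big(1-\bar a^NM(\xi)^N\big).$$
This polynomial has degree at most $n$, has no zeros in the closed disc, and satisfies $Q(0)=1-\epsilon^2$. Moreover,
$$d\tilde\mu=\tilde w\,|Q|^{-2}dm,\qquad(1-\epsilon)^2\le\tilde w\le T(1+\epsilon)^2 .$$
Multiplying a measure by a constant does not change its recurrence coefficients. Theorem 1 therefore gives
$$\arcsin|\tilde\alpha_n|\le\pi\,\gamma\Big(T\,\frac{(1+\epsilon)^2}{(1-\epsilon)^2}\Big).$$
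For $\epsilon\le1/2$, the right side is at most $\pi\gamma(9T)<\pi/2$, and also at most $\pi\gamma+C\epsilon$.

The mean value inequality for $\tilde\Phi_n^*/Q$ gives $\tilde h_n\ge(1-\epsilon)^2/Q(0)^2\ge1/4$. Testing the minimum in (F1) with $Q/Q(0)$ gives $\tilde h_n\le T(1+\epsilon)^2/Q(0)^2\le4T$.

Take $\kappa=\tilde h_n$ and $\beta=\tilde\alpha_nq(a)/\overline{q(a)}$, with $\beta=0$ if $q(a)=0$. Then (3.2) holds, and (3.1) follows from (3.3) and the Cauchy–Schwarz inequality. ∎

### 3.2 A model problem with constant jumps

We now construct weights with the fastest growth. They agree with a prescribed smooth weight outside an arc, which will be needed for Theorem 4. Functions with a power singularity, cut off at the scale $1/n$, already underlie the lower bounds in [3, 6]. Here the power is fixed by an RH problem.

Put $w_*=W_0\cos\pi\gamma$. By (1.3) and (F1), $w_*^2=h_0h_1$ for the weight $W$, so $1\le w_*\le T$. Fix the following data:

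- a number $\delta\in(0,\pi]$ and the arc $J=\{|t|<\delta\}$;
- a weight $v\in\mathcal W_T\cap C^\infty$ with $v=w_*$ on $J$;
- a constant $\eta\in\mathbb T$.

In the rest of this section, constants may also depend on $v$ and $\delta$.

Let $\chi=\operatorname{sgn}t$ on $J$ and $\chi=0$ elsewhere. The function $D=D_v$ is smooth and zero-free in the closed disc. On $\mathbb T$, set
$$Z=\eta z^ND/\bar D=\eta\,e^{i(Nt+\psi(t))},\qquad\psi=2\arg D,$$
and define the weight
$$w_N=W(i\chi Z)\ \text{ on }J,\qquad w_N=v\ \text{ on }\mathbb T\setminus J.\tag{3.4}$$

On each half of $J$, this weight is a fixed function of the fast variable $Z$. Matching the coefficients of $Z^0$ and $Z^1$ in the orthogonality relations leads to the following problem.

**Riemann–Hilbert problem for $E$.**

(a) $E\in H^2$ and $E(0)=1$.

(b) $E=e^{i\pi\gamma\chi}\,\bar E$ on $\mathbb T$.

(c) $|E(e^{it})|$ is comparable to $|t|^{-\gamma}$ near $t=0$ and is bounded elsewhere.

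A solution, with principal branches, is
$$E(z)=(1-e^{i\delta}z)^{\gamma/2}(1-e^{-i\delta}z)^{\gamma/2}(1-z)^{-\gamma}.$$
Indeed, on $\mathbb T$,
$$\arg E=\frac{\pi\gamma}{2}\chi,\qquad|E|=\Big|\frac{1-\cos\delta}{1-\cos t}-1\Big|^{\gamma/2}.\tag{3.5}$$
Note that $|E|$ is even in $t$ and is monotone on $(0,\delta)$ and on $(\delta,\pi)$.

Define the approximate solution
$$G=E/D,\qquad f^{\rm out}=G+\eta z^N\bar G=(E+Z\bar E)/D .$$

**Lemma 1.** *For large $N$,*
$$w_Nf^{\rm out}=\overline{ED}+\eta z^NED+r,\tag{3.6}$$
*where the Fourier coefficients of $r$ satisfy $|\hat r(j)|\le CN^{\gamma-1}$ for $1\le j\le n$.*

*Proof.* Outside $J$, the function $E$ is real and $w_N=|D|^2$, so (3.6) holds there with $r=0$. On $J$, expand $W$ in its Fourier series:
$$w_Nf^{\rm out}=\frac1D\sum_{k\in\mathbb Z}e_kZ^k,\qquad e_k=W_k(i\chi)^kE+W_{k-1}(i\chi)^{k-1}\bar E .$$
For $N\ge4\|\psi'\|_\infty$, the phase of $Z$ has derivative at least $N/2$. The series for $W(i\chi Z)$ then converges in $L^2(J)$, and the series above converges in $L^1(J)$.

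By (1.3) and the jump condition (b),
$$e_0=W_0\bar E\,\big(e^{i\pi\gamma\chi}-i\chi\sin\pi\gamma\big)=w_*\bar E,\qquad e_1=\overline{e_0}=w_*E .$$
Since $|D|^2=w_*$ on $J$, these two terms give $\overline{ED}+\eta z^NED$. So $r$ is the sum over $k\ne0,1$. For these $k$, on each half of $J$, the function $e_k$ equals $|E|$ times a constant of size $O(1/|k|)$.

Let $k\ne0,1$ and $1\le j\le n$. Then $|kN-j|\ge|k|N/2$, so the phase $\Theta(t)=k(Nt+\psi(t))-jt$ satisfies
$$|\Theta'|\ge|k|N/4,\qquad|\Theta''|\le C|k| .$$
Put $\rho=1/(|k|N)$, which is less than $\delta$ for large $N$. By (3.5), the integral of $|E/D|$ over $(0,\rho)$ is $O(\rho^{1-\gamma})$. On $(\rho,\delta)$, the supremum and the total variation of $|E|/D$ are $O(\rho^{-\gamma})$, and those of $1/\Theta'$ are $O(\rho)$. One integration by parts on $(\rho,\delta)$ therefore gives
$$\Big|\int_0^\delta\frac{|E|}{D}\,e^{i\Theta}dt\Big|\le C(|k|N)^{\gamma-1}.\tag{3.7}$$
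The same bound holds on $(-\delta,0)$. Since $\sum_{k\ne0}|k|^{\gamma-2}<\infty$, the lemma follows. ∎

### 3.3 The error estimate

No local parametrix at $z=1$ is needed, because positivity of the weight controls the error in $L^2$.

**Proposition 3.** *Let $f=\Phi_n^*+\eta z\Phi_n$ for the weight $w_N$ in (3.4). There are $c,K>0$ such that, for all large $N$,*
$$\frac1\rho\int_\rho^{2\rho}|f(e^{it})|^2dt\ge c\,\rho^{-2\gamma}\qquad\text{whenever}\quad\frac KN\le\rho\le\frac\delta4 .\tag{3.8}$$
*Consequently, for large $n$,*
$$\|\varphi_n\|_{1/\gamma}\ge c(\log n)^\gamma,\qquad\|\varphi_n\|_p\ge c_p\,n^{\gamma-1/p}\quad(1/\gamma<p\le\infty).\tag{3.9}$$

*Proof.* On $\{|t|>\rho\}$, the supremum and the total variation of $G$ are $O(\rho^{-\gamma})$. The argument leading to (3.7) therefore gives $|\hat G(j)|\le Cj^{\gamma-1}$ for $j\ge1$. Let $G_n$ be the Taylor polynomial of $G$ of degree $n$, and put $P=G_n+\eta z^N\overline{G_n}$. Since $\gamma<1/2$,
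$$\|P-f^{\rm out}\|_2\le CN^{\gamma-1/2}.$$

The polynomial $P$ has constant term $G(0)=1/D(0)>0$ and coefficient $\eta G(0)$ at $z^N$. Hence $d=P-G(0)f$ belongs to $\mathcal V_n$. The first two terms on the right of (3.6) have no Fourier coefficients in the range $1\le j\le n$, and $f$ is orthogonal to $\mathcal V_n$ for the weight $w_N$. Thus
$$\|d\|_2^2\le\int|d|^2w_N\,dm=\int(P-f^{\rm out})\,\bar d\,w_N\,dm+\int r\,\bar d\,dm\le CN^{\gamma-1/2}\|d\|_2 ,$$
where Lemma 1 is used in the last step. We conclude that
$$\|f-D(0)f^{\rm out}\|_2\le CN^{\gamma-1/2}.\tag{3.10}$$

For $0<t<\delta$, we have $|f^{\rm out}|^2=|E|^2|e^{i\pi\gamma}+Z|^2/w_*$. Integration by parts gives
$$\int_\rho^{2\rho}|e^{i\pi\gamma}+Z|^2dt=2\rho+O(1/N).$$
By (3.5), the $L^2$ norm of $f^{\rm out}$ over $(\rho,2\rho)$ is therefore at least $c\rho^{1/2-\gamma}$, provided that $\rho\le\delta/4$ and $N\rho$ is large. The error in (3.10) equals $C\rho^{1/2-\gamma}(N\rho)^{\gamma-1/2}$. Choosing $K$ large proves (3.8).

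On $\mathbb T$, we have $|f|\le2\sqrt T|\varphi_n|$. For $2\le p<\infty$, (3.8) and Hölder's inequality give
$$\int_\rho^{2\rho}|\varphi_n|^pdt\ge c_p\,\rho^{1-p\gamma}.$$
For $p=1/\gamma$, sum this over dyadic values of $\rho$. For $p>1/\gamma$, take $\rho=K/N$, and use (3.8) directly when $p=\infty$. This proves (3.9). ∎

## 4 Proofs of Theorems 2–4

### 4.1 Proof of Theorem 2: growth of the orthogonal polynomials

For the lower bound, apply Proposition 3 with $\delta=\pi$, $v\equiv w_*$ and $\eta=-1$. Then $\operatorname{Re}(i\chi Z)=\sin N|t|$, so $w_N$ is the weight described in the theorem. For bounded $n$, the weight $w=1$ suffices.

For the upper bound, we may assume $N\ge8$, since always $\|\varphi_n\|_\infty\le\sqrt N$. Let $q$ be one of the polynomials
$$q_+=\Phi_n^*+z\Phi_n,\qquad q_-=i(\Phi_n^*-z\Phi_n).$$
Both satisfy the hypotheses of Proposition 2 with $g=0$. Since $|b|<1$ in the open disc, they have no zeros there and satisfy $|q_\pm|\le2|\Phi_n^*|$. By (3.1) and (3.2), for $|a|^N\le1/2$ we have $\operatorname{Re}F(a)>0$ and
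$$c|q(a)|^2\le|F(a)|\le C|q(a)|^2,\qquad|\arg F(a)|\le\pi\gamma+C|a|^N.\tag{4.1}$$

We use the Schwarz–Pick lemma for a strip. If $L$ is analytic in $|a|<R$ and $|\operatorname{Im}L|\le Y$, then
$$|L'(a)|\le\frac{2Y}{\pi}\Big(\frac1{R-|a|}+\frac1{R+|a|}\Big).$$
Let $|a|=1-s$ with $4/N\le s\le1/2$. Choose $R=1-\sigma$ with $\sigma=\sqrt{s/N}$. Then $\sigma\le s/2$ and $R^N\le e^{-\sqrt{Ns}}\le1/2$. With $L=\log F$, (4.1) gives
$$\Big|\frac{F'(a)}{F(a)}\Big|\le\big(2\gamma+Ce^{-\sqrt{Ns}}\big)\Big(\frac1s+\frac{2\sigma}{s^2}+1\Big)\le\frac{2\gamma}{s}+C\Big(\frac{1}{N^{1/2}s^{3/2}}+1\Big).$$
The last term has a bounded integral over $4/N\le s\le1/2$. Integrating along radii and using (4.1) again, we obtain for $4/N\le s_0\le1/2$
$$\max_{|a|=1-4/N}|q(a)|\le C(Ns_0)^\gamma\max_{|a|=1-s_0}|q(a)| .$$

Every polynomial $q$ of degree at most $N$ satisfies
$$\|q\|_p\le R^{-N}\|q(R\,\cdot)\|_p,\qquad0<R<1,\quad 1\le p\le\infty,\tag{4.2}$$
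because the integral means of $z^Nq(1/z)$ increase with the radius. Take $p=\infty$ and $R=1-4/N$. Since $2\Phi_n^*=q_+-iq_-$ and $h_n\ge1$, it follows that
$$\|\varphi_n\|_\infty\le C(Ns_0)^\gamma\max_{|a|=1-s_0}|\Phi_n^*(a)| .\tag{4.3}$$
For $s_0=1/2$, the maximum is at most $2\|\Phi_n\|_2\le2\sqrt T$. This proves Theorem 2. ∎

*Proof of Corollary 1.* Set $w(e^{it})=V(\cos t)$ and $f=\Phi_{2n-1}^*+z\Phi_{2n-1}$. This is the unique polynomial of the form $1+\dots+z^{2n}$ that is orthogonal to $\mathcal V_{2n-1}$. Since $w$ is even in $t$, the function $z^{-n}f$ is a polynomial of degree $n$ in $\cos t$, orthogonal to those of lower degree. Also $2\le\int|f|^2w\,dm\le4T$. Hence $|p_n(\cos t)|$ is comparable to $|f(e^{it})|$, and the upper bound follows from Theorem 2.

For the lower bound, we may assume that $n$ is large. Let $w^\circ$ and $f^\circ$ be the weight and the polynomial of Proposition 3 with $N=n$, $\delta=\pi$, $v\equiv w_*$ and $\eta=(-1)^n$. The weight $w^\circ$ is even in $t$, and so is $w(z)=w^\circ(-z^2)$.

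The polynomial $f^\circ(-z^2)=1+\dots+z^{2n}$ is orthogonal to $\mathcal V_{2n-1}$ for $w$. For odd powers this follows from the symmetry $z\mapsto-z$, and for even powers from a change of variable. So it equals $f$. By (3.8) with $\rho=K/n$, we get $|p_n(x)|\ge cn^\gamma$ at some point with $|x|\le K/n$. ∎

### 4.2 Proof of Theorem 3: mean convergence

The operators $S_n$ are orthogonal projections in $L^2(w\,dm)$. By duality, it suffices in part (a) to consider $2<p<1/\gamma$. Constants may now depend on $p$.

Let $\Pi$ be the orthogonal projection onto $\mathcal V_n$, so that $S_{n-1}g=z^{-1}\Pi(zg)$. The antiunitary involution $g\mapsto z^N\bar g$ preserves $\mathcal V_n$, and therefore commutes with $\Pi$. Every $g$ can be written as $g_1+ig_2$ with $g_j=z^N\bar g_j$ and $|g_j|\le|g|$. We may thus assume $g=z^N\bar g$. Then $q=\Pi g$ satisfies the hypotheses of Proposition 2, and $F(0)=0$ because $q(0)=0$.

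Put $s=p/2$, so that $1<s<1/(2\gamma)$. We use a function of the type introduced by Pichorides [9]:
$$U(\varrho e^{i\theta})=\varrho^s\cos\big(s\min(|\theta|,\pi/s)\big),\qquad|\theta|\le\pi .$$
It is $C^1$ in the plane. It is harmonic for $|\theta|<\pi/s$ and equals $-\varrho^s$ elsewhere. Hence it is superharmonic, and so is $U\circ F$.

Fix $\theta_0$ with $\pi\gamma<\theta_0<\pi/(2s)$. By (3.1) and (3.2), we can choose $K\ge1$ and $\Lambda$, depending only on $T$ and $p$, so that the following holds on the circle $|a|=R=e^{-K/N}$.

- If $|q(a)|>\Lambda B(a)$, then $|\arg F(a)|\le\theta_0$ and $|F(a)|\ge c|q(a)|^2$.
- If $|q(a)|\le\Lambda B(a)$, then $|F(a)|\le CB(a)^2$.

In both cases,
$$U(F(a))\ge c|q(a)|^p-CB(a)^p .$$
The mean of the left side over this circle is at most $U(F(0))=0$. The Poisson integral is a contraction on $L^{p/2}$, so the mean of $B^p$ is at most $\|g\|_p^p$. Together with (4.2), this gives
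$$\|\Pi g\|_p\le Ce^K\|g\|_p ,$$
which is the required bound for $S_{n-1}$.

The bound for $\varphi_n$ follows from $\Phi_n=z^n-S_{n-1}z^n$. Convergence in $H^p$ follows because polynomials are dense there. This proves (a).

The lower bounds in (b) are contained in (3.9). For $2<p_0<1/\gamma<p$, part (a) and Theorem 2 give
$$\|\varphi_n\|_p^p\le\|\varphi_n\|_\infty^{p-p_0}\|\varphi_n\|_{p_0}^{p_0}\le C(T,p,p_0)\,n^{\gamma(p-p_0)} .$$
Letting $p_0$ approach $1/\gamma$ completes the proof. ∎

### 4.3 Proof of Theorem 4: a fixed weight

In the disc, $1\le|D_w|\le\sqrt T$. By (F3) and (4.3), for every fixed $s_0\in(0,1/2]$,
$$\limsup_{n\to\infty}n^{-\gamma}\|\varphi_n\|_\infty\le Cs_0^\gamma .$$
Letting $s_0\to0$ proves (a).

For (b), equip $\mathcal W_T$ with the weak-\* topology, in which it is compact and metrizable. For $k\ge1$, consider the sets
$$\mathcal U_k=\big\{w:\ \|\varphi_n\|_\infty>k\varepsilon_nn^\gamma\ \text{ and }\ \|\varphi_n\|_{1/\gamma}>k\ \text{ for some }n\ge k\big\},$$
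$$\mathcal X_k=\Big\{w:\ \int(w-1)(T-w)\,dm<1/k\Big\}.$$
The set $\mathcal U_k$ is open because each $\varphi_n$ depends continuously on $w$. The set $\mathcal X_k$ is open because $\int w^2dm$ is weak-\* lower semicontinuous. It is dense because it contains all weights with values in $\{1,T\}$, and rapidly oscillating weights of this kind approximate any element of $\mathcal W_T$.

To see that $\mathcal U_k$ is dense, fix $w\in\mathcal W_T$. Choose a small $\delta$ and a smooth $v\in\mathcal W_T$ that equals $w_*$ on $J$ and is close to $w$ in $L^1$. The weights $w_N$ in (3.4) differ from $v$ only on $J$, so they are close to $w$ in $L^1$, uniformly in $N$. By (3.9), they belong to $\mathcal U_k$ for large $N$.

By Baire's theorem, some weight belongs to all the sets $\mathcal U_k$ and $\mathcal X_k$. It takes only the values $1$ and $T$ almost everywhere, and it has the two stated growth properties.

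Finally, suppose that $1/p\notin(\gamma,1-\gamma)$. Then $p$ or its conjugate exponent $p'$ is at least $1/\gamma$. Also $\|\varphi_n\|_1\ge h_n^{-1/2}\ge T^{-1/2}$. Therefore
$$\|S_n-S_{n-1}\|_{L^p\to L^p}=\|\varphi_n\|_p\,\|w\varphi_n\|_{p'}\ge T^{-1/2}\|\varphi_n\|_{1/\gamma},$$
and the right side is unbounded. ∎

## References

[1] M. Alexis, A. Aptekarev and S. Denisov, Continuity of weighted operators, Muckenhoupt $A_p$ weights, and Steklov problem for orthogonal polynomials, *Int. Math. Res. Not.* (2022).

[2] M. U. Ambroladze, On the possible rate of growth of polynomials orthogonal with a continuous positive weight, *Mat. Sb.* **182** (1991).

[3] A. Aptekarev, S. Denisov and D. Tulyakov, On a problem by Steklov, *J. Amer. Math. Soc.* **29** (2016).

[4] C. I. Byrnes, S. V. Gusev and A. Lindquist, A convex optimization approach to the rational covariance extension problem, *SIAM J. Control Optim.* **37** (1998).

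[5] R. B. Crofoot, Multipliers between invariant subspaces of the backward shift, *Pacific J. Math.* **166** (1994).

[6] S. Denisov, The growth of polynomials orthogonal on the unit circle with respect to a weight $w$ that satisfies $w,w^{-1}\in L^\infty(\mathbb T)$, *Sb. Math.* **209** (2018).

[7] S. Denisov and K. Rush, Orthogonal polynomials on the circle for the weight $w$ satisfying conditions $w,w^{-1}\in\mathrm{BMO}$, *Constr. Approx.* **46** (2017).

[8] T. T. Georgiou and A. Lindquist, Kullback–Leibler approximation of spectral density functions, *IEEE Trans. Inform. Theory* **49** (2003).

[9] S. K. Pichorides, On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov, *Studia Math.* **44** (1972).

[10] E. A. Rakhmanov, On Steklov's conjecture in the theory of orthogonal polynomials, *Mat. Sb.* **108** (1979).

[11] B. Simon, *Orthogonal Polynomials on the Unit Circle, Part 1: Classical Theory*, Amer. Math. Soc., Providence, RI, 2005.

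[12] V. A. Steklov, Une méthode de la solution du problème de développement des fonctions en séries de polynomes de Tchébychef indépendante de la théorie de fermeture, *Izv. Ross. Akad. Nauk* **15** (1921).

[13] X.-B. Wu and S.-X. Xu, Gaussian unitary ensemble with jump discontinuities and the coupled Painlevé II and IV systems, *Nonlinearity* **34** (2021).
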